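\documentclass[11pt,leqno]{amsart}
\usepackage{amsfonts,amssymb,amsmath,amsthm}
\usepackage[margin=1in]{geometry}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\e}{\varepsilon}
\newcommand{\bn}{\mathbf{n}}
\newcommand{\bx}{\mathbf{x}}
\newcommand{\bX}{\mathbf{X}}
\newcommand{\bY}{\mathbf{Y}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\od}{\iint_{x\neq y}}
\DeclareMathOperator{\dv}{div}

\begin{document}

\title[Stable Equilibria of Point Charges]{Stable Equilibria of Point Charges on a Conductor via Inner Variations}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We consider point charges that lie on a closed connected smooth hypersurface of $\R^{d+1}$ and repel through the potential $|x-y|^{-s}$. First and second inner variations allow us to carry stability from the particle system to its continuum limit. For $d-1\le s<d$, a range that includes Coulomb's law, we show that every stable equilibrium, and so every local minimizer of the energy, approximates the equilibrium measure, whatever the shape of the conductor. For $N$ equal charges the error in the energy and in smooth averages is $O(N^{-(d-s)/d})$. On smooth conductors this extends the Faraday cage estimate of Korevaar and Monterie from global minimizers to all local minimizers. The Coulomb exponent is the exact threshold: for each $0<s<d-1$ we construct a conductor on which local minimizers have a continuum of different limiting distributions.
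\end{abstract}

\section{Introduction and Statements of the Main Results}

In electrostatics, a charge placed on a conductor is assumed to take the distribution of least energy. The charge is carried by finitely many particles, however, and particles that lose energy through friction stop at a local minimum, which need not be a global one. This paper asks whether the distinction survives when the number of particles is large.

Let $M\subset\R^{d+1}$, $d\ge2$, be a closed connected smooth hypersurface. Let $0<s<d$ and $g(z)=|z|^{-s}$, so that $s=d-1$ is Coulomb's law. For charges $m_1,\dots,m_N>0$ with $\sum m_i=1$, located at distinct points $\bx=(x_1,\dots,x_N)\in M^N$, set
\[
E(\bx):=\sum_{i\ne j}m_im_j\,g(x_i-x_j),\qquad \mu_\bx:=\sum_i m_i\delta_{x_i},\qquad \ell:=\Big(\sum_i m_i^2\Big)^{1/d}.
\]
For equal charges, $\ell=N^{-1/d}$. The continuum energy $I(\mu):=\iint g(x-y)\,d\mu\,d\mu$ has a unique minimizer $\sigma$ among probability measures on $M$, the \emph{equilibrium measure}; see \cite{La}. We call a critical point $\bx$ of $E$ a \emph{$\Lambda$-stable equilibrium} if
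\begin{equation}\label{stab}
\operatorname{Hess}E(\bx)(v,v)\ge-\Lambda\sum_i m_i|v_i|^2\qquad\text{for all } v_i\in T_{x_i}M,
\end{equation}
and a \emph{stable equilibrium} if this holds with $\Lambda=0$. Every local minimizer is a stable equilibrium.

Global minimizers with equal charges, the Fekete points, have been studied for a century. They converge to $\sigma$, and for Coulomb's law there are quantitative results of Sj\"ogren \cite{Sj}, Dahlberg \cite{Da}, Korevaar \cite{Ko} and G\"otz \cite{Go}. In particular, Korevaar and Monterie \cite{KM} proved a discrete form of the Faraday cage effect: the field of the Fekete points is $O(N^{-1/d})$ on compact subsets of the interior. For other exponents we refer to \cite{BHS,MM}, and to \cite{BGHM} for recent work on submanifolds. These results rest on comparison with distant competitors, and so they do not apply to local minimizers. Yet the number of local minimizers appears numerically to grow exponentially with $N$ \cite{EH}, and they are what a descent method finds. One may therefore ask:
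\begin{quote}
\emph{Must every stable equilibrium on a connected conductor be close to $\sigma$, or can a narrow neck trap a macroscopically wrong distribution of charge?}
\end{quote}
We have found no answer in the literature. The closest results we know concern continuum energies in Euclidean space or on closed manifolds, namely the dimension and regularity of Wasserstein local minimizers \cite{BCLR,CDM} and the absence of spurious local minimizers for the Coulomb discrepancy \cite{BV}. Local minimality of that kind is not known to follow from stability of the particles, which may hold only in a neighborhood that shrinks as $N$ grows.

Our approach comes from Le and Sternberg \cite{LS}; see also \cite{Le}. They observed that, although second variations of a sequence of energies are hard to compare with that of the limit, second \emph{inner} variations do converge and so transmit stability. Serfaty \cite{Se} and Rodiac \cite{Ro} use inner variations in a similar way for planar Ginzburg-Landau vortices. In our setting, the Hessian of $E$ on displacements $v_i=X(x_i)$ is a second inner variation of $I$. Our first main result is the following.

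\begin{thm}[Stable equilibria approximate the equilibrium measure]\label{main}
Let $d\ge2$ and $d-1\le s<d$, and let $M\subset\R^{d+1}$ be a closed connected smooth hypersurface.
\begin{itemize}
\item[(i)] Fix $\Lambda\ge0$. Along every sequence of $\Lambda$-stable equilibria with $\ell\to0$, we have $\mu_\bx\rightharpoonup\sigma$ and $E(\bx)\to I(\sigma)$.
\item[(ii)] There are constants $C=C(M,s)$ and $p=p(d)$ such that every stable equilibrium satisfies
\[
|E(\bx)-I(\sigma)|\le C\ell^{\,d-s},\qquad
\Big|\sum_i m_i\phi(x_i)-\int\phi\,d\sigma\Big|\le C\|\phi\|_{C^p(M)}\,\ell^{\,d-s}
\]
for all $\phi\in C^\infty(M)$.
\end{itemize}
\end{thm}

We prove part (i) in Section \ref{rig_sec} and part (ii) in Section \ref{rate_sec}.

By (i), along a sequence of equilibria that stays away from $\sigma$, the lowest eigenvalue of the Hessian tends to $-\infty$. Such sequences exist, for instance equally spaced equal charges on the equator of an ellipsoid of revolution. The order of the energy bound in (ii) cannot be improved, since it is attained by global minimizers on the sphere; see \cite{BHS,MM}. For solid conductors we obtain the following consequence.

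\begin{cor}[Faraday cage effect for local minimizers]\label{cage}
Let $s=d-1$, let $\Omega$ be the bounded domain enclosed by $M$, and let $\bx$ be a local minimizer of $E$ on $\overline\Omega^{N}$, $N\ge2$. Then all the charges lie on $M$, the estimates of Theorem \ref{main}(ii) hold, and for every compact $K\subset\Omega$,
\[
\sup_{y\in K}\Big|\sum_i m_i\nabla g(y-x_i)\Big|\le C(M,K)\,\ell .
\]
\end{cor}

Our second main result shows that trapping does occur for every exponent below Coulomb's.

\begin{thm}[Trapping below the Coulomb exponent]\label{trap}
Let $d\ge2$ and $0<s<d-1$. There are a smooth hypersurface $M$, diffeomorphic to a sphere and symmetric about the hyperplane $\{x^{d+1}=0\}$, and a number $\theta_0>0$ with the following property. If $|\theta-\frac12|<\theta_0$ and $N$ is large, then $N$ equal charges have a local minimizer $\bx^N$ with exactly $\lfloor\theta N\rfloor$ points in $\{x^{d+1}>0\}$. Every limit of $\mu_{\bx^N}$ gives this half-space mass $\theta$. If $\theta\neq\frac12$, no such limit equals $\sigma$, and $\liminf E(\bx^N)>I(\sigma)$.
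\end{thm}

This is proved in Section \ref{trap_sec}. Thus, for $0<s<d$, stable equilibria converge to $\sigma$ on every connected smooth conductor if and only if $s\ge d-1$. We do not treat $s\ge d$, conductors with edges, or the spacing of individual charges.

Let us describe the proof of Theorem \ref{main}. In Section \ref{var_sec} we average the second inner variation over rapidly oscillating shear flows of $M$, and find that the average has an exact expression on any hypersurface. Averaging second inner variations goes back to Lawson and Simons \cite{LaS}, and our random flows resemble those of Kraichnan \cite{Kr}. In Section \ref{lim_sec} we pass to the limit. Stability prevents any concentration of energy and gives the limit measure one derivative more than finite energy does. In Section \ref{rig_sec} we show that a critical measure with this regularity must be $\sigma$. This is where connectedness and the condition $s\ge d-1$ enter. To obtain the rate, we use flows that preserve $\sigma$, much as the acceleration field in \cite{LS} is chosen to preserve mass.

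\subsection*{Notation}
We put $\beta:=d-s$. For a pair of points we write $z=x-y$, $r=|z|$ and $q=r^2/2$. The outer unit normals at $x$ and $y$ are $\bn$ and $\bn'$, and $dS$ is surface measure. On $M\times M$,
\begin{equation}\label{geom}
\bn\cdot\bn'=1-\tfrac12|\bn-\bn'|^2=1+O(r^2),\qquad \bn\cdot z=O(r^2),\qquad \bn'\cdot z=O(r^2).
\end{equation}
We write $g=\Gamma(q)$, so that $\Gamma'=-s\,r^{-s-2}$. Vector fields are smooth, tangent to $M$, and act as derivations. For a field $X$, the operator $\bX:=X_x+X_y$ acts on functions of $(x,y)$. The fields
\[
L_{ij}:=n_i\partial_j-n_j\partial_i,\qquad 1\le i,j\le d+1,
\]
are tangent and divergence free on $M$, and $\sum_{i<j}L_{ij}^2=\Delta_M$. A hat denotes the Fourier transform in $\R^{d+1}$. Positive constants $c,C$ depend only on $M$ and $s$ unless indicated.

The operator $Gh(x):=\int_M g(x-y)h(y)\,dS(y)$ is a self-adjoint elliptic pseudodifferential operator of order $-\beta$ on $M$; see \cite[Chapter 7]{HW}. It is injective because $\hat g=c|\xi|^{s-d-1}>0$. Hence it is an isomorphism from $H^t(M)$ onto $H^{t+\beta}(M)$ for every $t$.

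\section{The Relationship Between the Hessian and Inner Variations}\label{var_sec}

\subsection{Inner variations}
Let $X$ be a vector field with flow $\Phi_t$. Differentiating $g(\Phi_tx-\Phi_ty)$ once and twice at $t=0$ gives
\begin{equation}\label{kernels}
\begin{split}
\bX g&=\nabla g(z)\cdot\big(X(x)-X(y)\big),\\
\bX^2g&=\nabla^2g(z)\big(X(x)-X(y),X(x)-X(y)\big)+\nabla g(z)\cdot\big(Z(x)-Z(y)\big),
\end{split}
\end{equation}
where $Z=(X\cdot\nabla)X$. Both kernels are $O(r^{-s})$. We define the first and second inner variations of the energy at a measure $\mu$ by
\[
\delta I(\mu,X):=\od\bX g\,d\mu\,d\mu,\qquad \delta^2I(\mu,X):=\od\bX^2g\,d\mu\,d\mu .
\]
These make sense both for discrete measures and for measures of finite energy. For $\mu=\mu_\bx$ they are the first two derivatives of $E(\Phi_tx_1,\dots,\Phi_tx_N)$ at $t=0$. At a critical point the acceleration does not contribute to the second derivative. Hence a $\Lambda$-stable equilibrium satisfies
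\begin{equation}\label{bridge}
\delta I(\mu_\bx,X)=0,\qquad \delta^2I(\mu_\bx,X)\ge-\Lambda\int|X|^2d\mu_\bx\qquad\text{for all }X.
\end{equation}
These are the only consequences of stability that we use.

\subsection{Averaging over shear flows}
For a function $F$ of $q$, define
\[
\cK[F](x,y):=\sum_{i<j}(L_{ij})_x(L_{ij})_y\,F(q).
\]
For $p$-vectors $\zeta,\zeta'$ and an orthonormal basis $\{b\}$ of $\R^{d+1}$ we have
\begin{equation}\label{wedge}
\sum_b\langle b\wedge\zeta,b\wedge\zeta'\rangle=(d+1-p)\langle\zeta,\zeta'\rangle .
\end{equation}
With $B:=\langle\bn\wedge z,\bn'\wedge z\rangle$, it follows that
\begin{equation}\label{KF}
\cK[F]=-d\,F'\,\bn\cdot\bn'-F''B=-(d\,F'+2qF'')\,\bn\cdot\bn'+F''(\bn\cdot z)(\bn'\cdot z).
\end{equation}
In particular, by \eqref{geom},
\begin{equation}\label{power}
F'=-r^{-t}\quad\Longrightarrow\quad \cK[F]=(d-t)r^{-t}+O(r^{2-t}).
\end{equation}
For $\kappa>0$, let $F_\kappa$ be a primitive of $(1-e^{-\kappa^2q})\Gamma'(q)$. Then $|\cK[F_\kappa]|\le C_\kappa r^{-s}$.

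The next lemma is the main use of stability. Note that its right-hand side does not depend on $\kappa$.

\begin{lemma}[Averaged stability inequality]\label{avg}
Let $\bx$ be a $\Lambda$-stable equilibrium and $\mu=\mu_\bx$. For all $a\in C^\infty(M)$ and $\kappa>0$,
\[
\od a(x)a(y)\,\cK[F_\kappa]\,d\mu\,d\mu\le\frac12\sum_{i<j}\delta^2I(\mu,aL_{ij})+\frac{d\Lambda}2\int a^2d\mu .
\]
\end{lemma}

We also need to integrate these kernels against smooth densities.

\begin{lemma}[Integration against smooth densities]\label{smooth}
Let $h\in C^\infty(M)$. For every $x\in M$,
\[
\int_M\bX g\;h(y)\,dS(y)=XGh-G\dv(hX),\qquad \int_M\cK[F_\kappa]\,dS(y)=0 .
\]
If $\dv(hX)=0$, then also $\int_M\bX^2g\;h(y)\,dS(y)=X^2Gh$.
\end{lemma}

We now prove the two lemmas.

\begin{proof}[Proof of Lemma \ref{avg}]
For $e\in\R^{d+1}$ and $i<j<k$, let $V:=e_iL_{jk}+e_jL_{ki}+e_kL_{ij}$. Then $V\phi$ is the $ijk$ component of $e\wedge\bn\wedge\nabla\phi$, and so $V(e\cdot x)=0$. Put
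\[
W:=aV,\qquad X:=\cos(\kappa e\cdot x)\,W,\qquad Y:=\sin(\kappa e\cdot x)\,W.
\]
Since $W$ annihilates the trigonometric factors, we have $|X|^2+|Y|^2=|W|^2$ and
\begin{equation}\label{shear}
\bX^2g+\bY^2g=\mathbf W^2g-2\chi\,a(x)a(y)\,V_xV_yg,\qquad \chi:=1-\cos(\kappa e\cdot z).
\end{equation}
We sum over $i<j<k$ and take the expectation $\mathbb E$ over a standard Gaussian vector $e$. Each pair of indices lies in $d-1$ triples. Therefore $\mathbf W^2g$ becomes $d-1$ times the sum of the corresponding kernels for the fields $aL_{ij}$, $i<j$, and $|W|^2$ becomes $(d-1)d\,a^2$.

For the last term of \eqref{shear}, \eqref{wedge} gives
\[
\sum_{i<j<k}V_xV_yg=-(d-1)\Gamma'\,\langle e\wedge\bn,e\wedge\bn'\rangle-\Gamma''\,\langle e\wedge\bn\wedge z,e\wedge\bn'\wedge z\rangle .
\]
Let $D(q):=1-e^{-\kappa^2q}=\mathbb E\chi$. Differentiating the Gaussian characteristic function twice, we find $\mathbb E[\chi\,e\otimes e]=D\,\mathrm{Id}+D'z\otimes z$. Using \eqref{wedge} again,
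\[
\mathbb E\Big[\chi\sum_{i<j<k}V_xV_yg\Big]=-(d-1)\Big[\Gamma'\big(d\,D\,\bn\cdot\bn'+D'B\big)+\Gamma''DB\Big]=(d-1)\,\cK[F_\kappa],
\]
where the last equality is \eqref{KF} with $F_\kappa'=D\Gamma'$. Now integrate \eqref{shear} against $\mu\otimes\mu$ off the diagonal, apply \eqref{bridge} to $X$ and $Y$, and divide by $2(d-1)$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{smooth}]
Replace $q$ by $q+\e$ in $\Gamma$ and $F_\kappa$. The kernels become smooth, and the identities follow by integration by parts in $y$. The regularized kernels on the left are bounded by a multiple of $r^{-s}$ uniformly in $\e$, and they converge locally uniformly off the diagonal. Hence the left-hand sides converge uniformly in $x$ to continuous functions. The right-hand sides converge as distributions, and their limits are smooth.
\end{proof}

\section{Passage to the Limit in the Inner Variations}\label{lim_sec}

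The following theorem holds for all $0<s<d$. It assumes no bound on the energies.

\begin{thm}[Limits of the inner variations]\label{limit}
There is $\tau\in(s,d)$ such that every $\Lambda$-stable equilibrium satisfies
\begin{equation}\label{tau}
\od r^{-\tau}d\mu_\bx\,d\mu_\bx\le C(1+\Lambda).
\end{equation}
Suppose that $\mu_\bx\rightharpoonup\mu$ along a sequence of $\Lambda$-stable equilibria with $\ell\to0$ and $\Lambda$ fixed. Then:
\begin{itemize}
\item[(i)] $E(\bx)\to I(\mu)$, and the first and second inner variations at $\mu_\bx$ converge to those at $\mu$. In particular, $\delta I(\mu,X)=0$ for all $X$.
\item[(ii)] $\mu=f\,dS$ with $f\in H^{1-\beta/2}(M)$, in the sense of distributions.
\end{itemize}
\end{thm}

\begin{proof}
Choose $\alpha\in(0,1)$ such that $\tau:=s+2-2\alpha<d$. We apply Lemma \ref{avg} with $a=1$ and integrate against the finite measure $\kappa^{-2\alpha-1}d\kappa$ on $[1,\infty)$. Writing $\int_1^\infty=\int_0^\infty-\int_0^1$, we have
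\[
\int_1^\infty F_\kappa'(q)\,\kappa^{-2\alpha-1}d\kappa=-c\,r^{-\tau}+r^{-s}h(q)
\]
with $h$ entire. By \eqref{KF} and \eqref{power}, the resulting kernel is $c(d-\tau)r^{-\tau}+O(r^{-s})$. Thus
\[
\od r^{-\tau}d\mu_\bx\,d\mu_\bx\le C\od r^{-s}d\mu_\bx\,d\mu_\bx+C\Lambda .
\]
Since $r^{-s}\le\e r^{-\tau}+C_\e$, we obtain \eqref{tau}.

(i) The diagonal has $\mu_\bx\otimes\mu_\bx$-measure $\ell^d\to0$. Testing with $\min(r^{-\tau},T)$ and letting $T\to\infty$, we see that $\iint r^{-\tau}d\mu\,d\mu<\infty$. Let $K$ be continuous off the diagonal with $K=O(r^{-s})$. The region $0<r<\e$ contributes $O(\e^{\tau-s})$ to its integral, uniformly along the sequence and in the limit. Hence
\begin{equation}\label{conv}
\od K\,d\mu_\bx\,d\mu_\bx\to\iint K\,d\mu\,d\mu .
\end{equation}
Taking $K=g$, $\bX g$ and $\bX^2g$ proves (i).

(ii) By \eqref{conv} and Lemma \ref{avg}, there is a constant $C_0$ independent of $\kappa$ such that
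\begin{equation}\label{C0}
\iint\cK[F_\kappa]\,d\mu\,d\mu\le C_0 .
\end{equation}
From $-\Gamma'(q)=c\int_0^\infty e^{-tq}t^{s/2}dt$ we obtain
\[
\cK[F_\kappa]=\int_0^\infty\cK[e^{-tq}]\,w_\kappa(t)\,dt,\qquad w_\kappa(t):=\frac ct\Big(t^{s/2}-(t-\kappa^2)_+^{s/2}\Big).
\]
We have $0\le w_\kappa\le C\kappa^2t^{s/2-2}$ and $|\cK[e^{-tq}]|\le Ct(1+tq)e^{-tq}$. The integral therefore converges absolutely, with bound $C\kappa^2r^{-s}$, and Fubini's theorem applies in \eqref{C0}.

Define distributions on $\R^{d+1}$ by $T_{ij}(\phi):=\int L_{ij}\phi\,d\mu$. Then
\[
\iint\cK[e^{-tq}]\,d\mu\,d\mu=c\,t^{-(d+1)/2}\sum_{i<j}\int e^{-|\xi|^2/2t}|\widehat T_{ij}(\xi)|^2d\xi\ge0 .
\]
As $\kappa\to\infty$, $w_\kappa$ increases to $c\,t^{s/2-1}$. Monotone convergence in \eqref{C0} gives
\[
\sum_{i<j}\int|\xi|^{s-d-1}|\widehat T_{ij}(\xi)|^2d\xi<\infty,
\]
so $T_{ij}\in H^{-(1+\beta)/2}(\R^{d+1})$. The value $T_{ij}(\phi)$ depends only on $\phi|_M$, and the trace map from $H^{(1+\beta)/2}(\R^{d+1})$ to $H^{\beta/2}(M)$ has a bounded right inverse. Hence $L_{ij}\mu\in H^{-\beta/2}(M)$. It follows that $\Delta_M\mu\in H^{-1-\beta/2}(M)$, and (ii) follows by elliptic regularity.
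\end{proof}

\section{Identification of the Limit}\label{rig_sec}

In this section and the next we assume $d-1\le s<d$, that is, $0<\beta\le1$. For a measure $\mu$ on $M$ we write
\[
U_t(x):=\int|x-y|^{-t}d\mu(y),\qquad U:=U_s,\qquad x\in\R^{d+1}.
\]

\begin{thm}[Rigidity of regular critical measures]\label{rigid}
Let $\mu=f\,dS$ be a probability measure with $f\in H^{1-\beta/2}(M)$, and suppose that $\delta I(\mu,X)=0$ for all $X$. Then $U$ is constant on $M$, $U_{s+1}=\infty$ at every point of $M$, and $\mu=\sigma$.
\end{thm}

Criticality says only that there is no tangential force where there is charge. A priori, $U$ could take different values on different parts of the support. We exclude this with the following inequality of Kato type. The convexity argument in its proof is the one familiar from \cite{CC}.

\begin{lemma}\label{kato}
Under the assumptions of Theorem \ref{rigid}, there are constants $c_0,C_0>0$ such that
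\[
\Delta_MU\ge\mathbf 1_{\{f=0\}}\,\big(c_0\,U_{s+2}-C_0\big)
\]
in the sense of distributions on $M$.
\end{lemma}

\begin{proof}
Note that $f\in L^2(M)$ and $U=Gf\in H^{1+\beta/2}(M)$.

\smallskip\noindent
{\bf Claim 1:} \emph{$f\,\nabla_MU=0$ almost everywhere.}

For smooth $h$, Lemma \ref{smooth} gives $\iint\bX g\;h(x)h(y)\,dS\,dS=2\int h\,XGh\,dS$. Both sides are continuous in $h\in H^{1-\beta/2}$, the left one by Schur's test. Hence $\int f\,XU\,dS=0$ for all $X$, which proves the claim.

\smallskip\noindent
{\bf Claim 2:} \emph{If $\psi\in H^{1-\beta/2}(M)$ vanishes a.e.\ on $\{f=0\}$, then $\langle\Delta_MU,\psi\rangle=0$.}

Let $L=L_{ij}$, with flow $\Phi_t$, and let $u:=LU\in H^{\beta/2}$. It suffices to show that $\langle u,L\psi\rangle=0$. We have
\[
\langle u,L\psi\rangle=\lim_{t\to0}\frac1t\int u\,(\psi\circ\Phi_t-\psi)\,dS .
\]
By Claim 1, $u\psi=0$ a.e. So at almost every point where the integrand is nonzero, $\psi=0$ and $u\circ\Phi_t=0$. The integral is therefore bounded by
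\[
\|u\circ\Phi_t-u\|_{L^2}\,\|\psi\circ\Phi_t-\psi\|_{L^2}=o(t^{\beta/2})\,o(t^{1-\beta/2})=o(t).
\]
Here we used that $\|v\circ\Phi_t-v\|_{L^2}=o(t^\theta)$ for $v\in H^\theta$ and $0<\theta<1$, which follows by interpolation and density.

\smallskip\noindent
{\bf Claim 3:} \emph{Let $c_1:=s(s+2-d)>0$ and
\[
\cD(h,\psi):=\frac{c_1}2\iint r^{-s-2}\big(h(x)-h(y)\big)\big(\psi(x)-\psi(y)\big)\,dS\,dS .
\]
There are $b\in L^\infty(M)$ and an integral operator $\mathcal R$ with kernel $O(r^{-s})$ such that, for all $h,\psi\in H^{1-\beta/2}(M)$,}
\begin{equation}\label{lap}
\langle\Delta_MGh,\psi\rangle=-\cD(h,\psi)+\int\psi\,(\mathcal Rh+bh)\,dS .
\end{equation}

Let $g_\e:=\Gamma(q+\e)$, with associated operator $G_\e$, and let $H:=\dv_M\bn$. With the derivatives of $\Gamma$ evaluated at $q+\e$,
\[
\Delta_{M,x}\,g_\e=\big(2q\Gamma''+d\,\Gamma'\big)-\big(\Gamma''(\bn\cdot z)^2+\Gamma'H\,\bn\cdot z\big).
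\]
The first bracket is symmetric in $(x,y)$, is bounded by $Cr^{-s-2}$, and tends to $c_1r^{-s-2}$. The second is bounded by $Cr^{-s}$, by \eqref{geom}, and converges pointwise. For smooth $h$ and $\psi$, write
\[
\Delta_MG_\e h(x)=\int\Delta_{M,x}\,g_\e\;\big(h(y)-h(x)\big)\,dS(y)+h(x)\,\Delta_MG_\e1(x).
\]
Multiply by $\psi$, integrate, symmetrize the contribution of the first bracket, and let $\e\to0$. This gives \eqref{lap} with $b=\Delta_MG1-\mathcal R1$. Since $s+2=d+2(1-\beta/2)$, the form $\cD$ is a multiple of the Gagliardo form of $H^{1-\beta/2}(M)$. The general case follows by density.

\smallskip
We can now conclude. Let $\phi\ge0$ be smooth. For $\delta>0$ and $t,t'\ge0$, set
\[
\eta_\delta(t):=(1-t/\delta)_+,\qquad P_\delta(t):=\int_0^t\eta_\delta,\qquad J_\delta(t,t'):=P_\delta(t)+\eta_\delta(t)(t'-t)-P_\delta(t').
\]
Then $J_\delta\ge0$, because $P_\delta$ is concave. Claim 2 applies to $\psi=\phi\,(1-\eta_\delta(f))$, so $\langle\Delta_MU,\phi\rangle=\langle\Delta_MU,\phi\,\eta_\delta(f)\rangle$. By \eqref{lap} and the definition of $J_\delta$,
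\begin{multline*}
\langle\Delta_MU,\phi\rangle=c_1\iint r^{-s-2}\phi(x)\,J_\delta\big(f(x),f(y)\big)\,dS\,dS\\
-\cD\big(P_\delta(f),\phi\big)+\int\phi\,\eta_\delta(f)\,(\mathcal Rf+bf)\,dS .
\end{multline*}
Let $\delta\to0$. The second term on the right tends to zero by dominated convergence, since $|P_\delta(t)-P_\delta(t')|\le\min(\delta,|t-t'|)$. Also $\eta_\delta(f)\to\mathbf 1_{\{f=0\}}$ and $J_\delta(0,t')\to t'$. Fatou's lemma yields
\[
\langle\Delta_MU,\phi\rangle\ge\int_{\{f=0\}}\phi\,\big(c_1U_{s+2}+\mathcal Rf\big)\,dS .
\]
Finally, the kernel of $\mathcal R$ is bounded in absolute value by $\frac{c_1}2r^{-s-2}+C_0$. This proves the lemma with $c_0=c_1/2$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{rigid}]
We first show that $U$ is continuous. By Lemma \ref{kato}, $\Delta_MU+C_0$ is a finite positive measure. Let $U^*$ be its potential with respect to a positive Green function of $M$. Then $U+U^*$ is constant almost everywhere on $M$. The average of either kernel over a small ball of $M$ centered at $x$ is at most a constant times its value at $x$. So at every point, each of the two potentials is the limit of its averages over small balls, and $U+U^*$ is constant everywhere on $M$. Both summands are nonnegative and lower semicontinuous, so both are continuous on $M$.

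By the continuity principle \cite[Theorem 1.7]{La}, a Riesz potential whose restriction to the support of the measure is continuous is continuous everywhere. Thus $U\in C(\R^{d+1})$.

Let $x_0$ be a maximum point of $U$ on $M$. Since $s\ge d-1$, the function $U$ is subharmonic in $\R^{d+1}\setminus M$, and it tends to zero at infinity. Hence $U\le U(x_0)$ in $\R^{d+1}$, with strict inequality in the unbounded component of $\R^{d+1}\setminus M$. By Hopf's lemma, $t\mapsto U(x_0+t\bn)$ has a strictly negative upper right derivative at $t=0$. As $t=0$ is a maximum point, this function is not differentiable there.

On the other hand, \eqref{geom} gives $|x_0+t\bn-y|\ge\frac12|x_0-y|$ for $y\in M$ and small $|t|$. If $U_{s+1}(x_0)$ were finite, dominated convergence would make the function differentiable at $t=0$. Therefore $U_{s+1}(x_0)=\infty$, and so $U_{s+2}(x_0)=\infty$.

By lower semicontinuity, $c_0U_{s+2}>C_0$ near $x_0$. Lemma \ref{kato} then gives $\Delta_MU\ge0$ near $x_0$, and by the strong maximum principle $U$ is constant on a neighborhood of $x_0$ in $M$. The set of maximum points is thus open and closed. Since $M$ is connected, $U$ is constant on $M$, and $U_{s+1}=\infty$ everywhere on $M$.

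Finally, since $U$ is constant on $M$, we have $I(\sigma)=I(\mu)+I(\sigma-\mu)$. The kernel $g$ is strictly positive definite, so $\mu=\sigma$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}(i)]
By Theorems \ref{limit} and \ref{rigid}, every subsequential limit of $\mu_\bx$ equals $\sigma$, and the energies converge.
\end{proof}

The argument also gives the following classical properties of $\sigma$, which we need below.

\begin{cor}\label{density}
We have $\sigma=\rho\,dS$ with $\rho\in C^\infty(M)$, $\rho>0$ and $G\rho=I(\sigma)$ on $M$.
\end{cor}

\begin{proof}
Global minimizers with equal charges are stable, so $\sigma$ satisfies the hypotheses of Theorem \ref{rigid}. Hence $G\rho$ is constant, equal to $I(\sigma)$, and $\rho$ is smooth. If $\rho(x_0)=0$, then $\rho(y)\le C|x_0-y|$. This would give $U_{s+1}(x_0)<\infty$, a contradiction.
\end{proof}

\section{The Rate of Convergence}\label{rate_sec}

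\subsection{A renormalized distance to equilibrium}
Let $\mu=\mu_\bx$, $\nu:=\mu-\sigma$ and $\omega:=\rho^{-1}\nu=\rho^{-1}\mu-dS$. We measure the size of $\omega$ by
\[
\cE:=\int_{\R^{d+1}}w\,|\hat\omega|^2d\xi+\iint_{0<r\le\ell}r^{-s}d\mu\,d\mu+\ell^\beta,\qquad w(\xi):=(1+|\xi|)^{s-d-1}(1+\ell|\xi|)^{-d}.
\]
This is finite because $\hat\omega$ is bounded and $s<d$.

Fix an even integer $k\ge d+1$. We say that $K(x,y)$ is a \emph{kernel of order $t$ with constant $A$} if it is smooth for $x\ne y$ in $\R^{d+1}$ and
\[
|\nabla^jK|\le A\,r^{-t-j}\qquad\text{for } j\le2k\text{ and }0<r\le4(1+\operatorname{diam}M).
\]
The next lemma plays the role of the commutator estimates for modulated energies in \cite{NRS}. We give a direct proof, because our background measure is carried by a hypersurface.

\begin{lemma}\label{comm}
\begin{itemize}
\item[(i)] If $K$ has order $t\in(0,s]$ with constant $A$, then
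\[
\Big|\od K\,d\omega\,d\omega\Big|\le CA\Big(\int(1+|\xi|)^{t-s}w\,|\hat\omega|^2d\xi+\ell^{\,s-t}\cE\Big).
\]
In particular, the left-hand side is at most $CA\cE$.
\item[(ii)] We have $\displaystyle\od g\,d\omega\,d\omega\ge c\,\cE-C\ell^\beta$.
\end{itemize}
\end{lemma}

\begin{proof}
(i) Using a dyadic partition of unity in $r$, split $K$ on $M\times M$ into a part supported in $\{r\le\ell\}$ and pieces $K_\lambda$, where $\lambda=2\ell,4\ell,\dots$ and $\lambda\le C$. Each $K_\lambda$ is smooth, is supported in $\{r\le\lambda\}$, and satisfies $|\nabla^jK_\lambda|\le CA\lambda^{-t-j}$.

Since $\int_{\{r\le\ell\}}r^{-s}dS(y)\le C\ell^\beta$, the first part contributes at most $CA\ell^{s-t}\cE$. For the other pieces, let $Q:=(1-\lambda^2\Delta)^{k/2}$ and $u:=Q^{-1}\omega\in L^2(\R^{d+1})$. By Schur's test,
\[
\Big|\iint K_\lambda\,d\omega\,d\omega\Big|=\Big|\iint(Q_xQ_yK_\lambda)\,u(x)u(y)\,dx\,dy\Big|\le CA\,\lambda^{d+1-t}\int(1+\lambda|\xi|)^{-2k}|\hat\omega|^2d\xi .
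\]
It remains to observe that $\sum_\lambda\lambda^{d+1-t}(1+\lambda|\xi|)^{-2k}\le C(1+|\xi|)^{t-s}w(\xi)$.

(ii) We have $g=c\int_0^\infty e^{-r^2/\lambda^2}\lambda^{-s-1}d\lambda$. Let $g_1$ be the same integral with the additional factor $\min\{1,(\lambda/\ell)^d\}$, and let $g_2:=g-g_1\ge0$.

The kernel $g_1$ is continuous and $g_1(0)=C\ell^{-s}$. Restricting the integral to $\lambda\simeq(1+|\xi|)^{-1}$ shows that $\hat g_1\ge c\,w$. The diagonal has $\omega\otimes\omega$-measure at most $C\ell^d$. Hence
\[
\od g_1\,d\omega\,d\omega\ge c\int w\,|\hat\omega|^2d\xi-C\ell^\beta .
\]
For $g_2$, restricting to $r/4\le\lambda\le r/2$ shows that $g_2\ge c\,r^{-s}$ when $r\le\ell$. Moreover, $\int g_2\,dS(y)\le C\int_0^\ell\lambda^{d-s-1}d\lambda= C\ell^\beta$. Expanding $\omega=\rho^{-1}\mu-dS$, we get
\[
\od g_2\,d\omega\,d\omega\ge c\iint_{0<r\le\ell}r^{-s}d\mu\,d\mu-C\ell^\beta .
\]
Adding the two inequalities proves (ii).
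\end{proof}

\subsection{Proofs of the quantitative estimates}
The second inner variation will bound $\cE$ by the square of the low frequencies of $\omega$. The first inner variation will bound those frequencies by $\cE$.

\begin{proof}[Proof of Theorem \ref{main}(ii)]
By \eqref{tau}, it suffices to consider small $\ell$. We extend all smooth functions and fields on $M$ to compactly supported ones on $\R^{d+1}$. By \eqref{kernels}, $\bX g$ and $\bX^2g$ are then kernels of order $s$.

\smallskip\noindent
{\bf Step 1.} Apply Lemma \ref{avg} with $\Lambda=0$ and $a=1/\rho$. The fields $X_{ij}:=\rho^{-1}L_{ij}$ satisfy $\dv(\rho X_{ij})=0$, and $G\rho$ is constant. By Lemma \ref{smooth}, the symmetric kernels on both sides therefore integrate to zero against $\sigma$ in each variable. So we may replace $\mu$ by $\nu$ on both sides:
\begin{equation}\label{quad}
\od\cK[F_\kappa]\,d\omega\,d\omega\le\frac12\sum_{i<j}\od\rho(x)\rho(y)\,\bX_{ij}^2g\;d\omega\,d\omega\le C\cE .
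\end{equation}
The last constant comes from Lemma \ref{comm}(i) and does not depend on $\kappa$.

Next, $F_\kappa'=-\frac s2\kappa^2r^{-s}+r^{2-s}h_\kappa(q)$ with $h_\kappa$ entire. By \eqref{KF},
\[
\cK[F_\kappa]=\tfrac12s(d-s)\kappa^2\,g+K_\kappa\qquad\text{on }M\times M,
\]
where $K_\kappa$ is the restriction of a kernel of order $s-2$. To see this, let $\delta$ be the signed distance to $M$, and write the quantities in \eqref{geom} as
\[
\tfrac12|\nabla\delta(x)-\nabla\delta(y)|^2,\qquad\nabla\delta(x)\cdot z-\delta(x)+\delta(y),\qquad\nabla\delta(y)\cdot z-\delta(x)+\delta(y).
\]
These expressions vanish to second order on the diagonal of $\R^{d+1}\times\R^{d+1}$.

In particular, $K_\kappa$ has order $s-\frac12>0$. Inserting both parts of Lemma \ref{comm} into \eqref{quad}, we obtain
\[
c\,\kappa^2\cE\le C\cE+C_\kappa\Big(\ell^\beta+\ell^{1/2}\cE+\int(1+|\xi|)^{-1/2}w\,|\hat\omega|^2d\xi\Big).
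\]
With $\mathcal M:=\sup_{|\xi|\le R}|\hat\omega(\xi)|$, the last integral is at most $R^{-1/2}\cE+C_R\mathcal M^2$. Fix $\kappa$ large, and then fix $R$ large. For small $\ell$ we conclude that
\begin{equation}\label{one}
\cE\le C(\mathcal M^2+\ell^\beta).
\end{equation}

\smallskip\noindent
{\bf Step 2.} Given $\phi\in C^\infty(M)$, let
\[
h:=G^{-1}\phi-\rho\int_MG^{-1}\phi\,dS,\qquad Y:=\rho^{-1}\nabla_M(-\Delta_M)^{-1}h .
\]
This is well defined because $\int h\,dS=0$, and we have $-\dv(\rho Y)=h$. By Lemma \ref{smooth},
\[
\int\bY g\,d\sigma(y)=Gh .
\]
The function $Gh$ differs from $\phi$ by a constant, and $\int Gh\,d\sigma=\int h\,G\rho\,dS=0$. Expanding $\delta I(\mu,Y)=0$ with $\mu=\sigma+\nu$, we find
\[
2\int\phi\,d\nu=-\od\rho(x)\rho(y)\,\bY g\;d\omega\,d\omega .
\]
By elliptic regularity and the Sobolev embedding, $\|Y\|_{C^{2k+1}}\le C\|\phi\|_{C^p}$ for some $p=p(d)$. Lemma \ref{comm}(i) gives
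\begin{equation}\label{two}
\Big|\int\phi\,d\nu\Big|\le C\|\phi\|_{C^p}\,\cE .
\end{equation}

\smallskip\noindent
{\bf Step 3.} Apply \eqref{two} to the real and imaginary parts of $\rho^{-1}e^{-i\xi\cdot x}$ with $|\xi|\le R$. Together with \eqref{one}, this gives
\[
\mathcal M\le C(\mathcal M^2+\ell^\beta).
\]
By Theorem \ref{main}(i), $\mathcal M\to0$ as $\ell\to0$, uniformly over all stable equilibria. Hence $\mathcal M\le C\ell^\beta$ for small $\ell$, and then $\cE\le C\ell^\beta$ by \eqref{one}.

The second estimate of the theorem now follows from \eqref{two}. For the first, $G\rho=I(\sigma)$ gives
\[
E(\bx)-I(\sigma)=\od\rho(x)\rho(y)\,g\;d\omega\,d\omega,
\]
which is $O(\cE)$ by Lemma \ref{comm}(i).
\end{proof}

\begin{proof}[Proof of Corollary \ref{cage}]
Suppose that $x_i\in\Omega$. The harmonic function $y\mapsto\sum_{j\ne i}m_jg(y-x_j)$ then has a local minimum at $x_i$, so it is constant, which is absurd. Thus $\bx\in M^N$, and $\bx$ is a stable equilibrium. The potential of $\sigma$ is harmonic in $\Omega$, continuous on $\overline\Omega$ and constant on $M$, so its gradient vanishes in $\Omega$. Apply Theorem \ref{main}(ii) to the components of $\phi=\nabla g(y-\cdot)$ for $y\in K$.
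\end{proof}

\section{Trapping Below the Coulomb Exponent}\label{trap_sec}

For $s<d-1$, the potential of a charged sphere is higher at the center than on the sphere. A neck placed at the center therefore acts as a barrier.

\begin{proof}[Proof of Theorem \ref{trap}]
Let $\sigma_0$ be the uniform probability measure on the unit sphere, and let $I_0:=I(\sigma_0)$. Its potential is continuous, equals $I_0$ on the sphere, and is strictly superharmonic in the unit ball $B_1$. It is therefore larger than $I_0$ in $B_1$. Evaluating at the origin gives $I_0<1$. It also follows that every probability measure $\mu$ of finite energy on $\overline B_1$ satisfies
\begin{equation}\label{near}
I(\mu-\sigma_0)\le I(\mu)-I_0 .
\end{equation}

For small $\delta>0$, choose a smooth hypersurface $M\subset\overline B_1$ that is diffeomorphic to a sphere, is symmetric about $\{x^{d+1}=0\}$, contains the caps
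\[
S_\pm:=\{|x|=1,\ \pm x^{d+1}\ge\delta\},
\]
and meets $\{x^{d+1}=0\}$ only inside $B_\delta$. One obtains such an $M$ by cutting a thin, deep groove into the ball along its equator and rounding the edges.

Let $M_\pm:=M\cap\{\pm x^{d+1}\ge0\}$, and let $\sigma_\pm$ be the uniform probability measures on $S_\pm$. Their potentials $u_\pm$ are continuous, and $I(\sigma_\pm)\le C$ with $C$ independent of $\delta$. Given $\e>0$, for $\delta$ and $\theta_0$ small we have
\[
I\big(\theta\sigma_++(1-\theta)\sigma_-\big)\le I_0+\e\qquad\text{whenever }|\theta-\tfrac12|<\theta_0 .
\]

Let $\bx^N$ minimize $E$ over $M_+^{\lfloor\theta N\rfloor}\times M_-^{N-\lfloor\theta N\rfloor}$, with equal charges. Comparison with independent random points of laws $\sigma_\pm$ gives $\limsup E(\bx^N)\le I_0+\e$. By lower semicontinuity, every limit $\mu$ of $\mu_{\bx^N}$ satisfies $I(\mu)\le I_0+\e$. Since $\int u_\pm\,d\sigma_0=I_0$, the Cauchy-Schwarz inequality for $I$ and \eqref{near} give
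\[
\int u_\pm\,d\mu\le I_0+C\sqrt\e .
\]
Moving a single point $x_i$ to a random point of its own cap cannot lower the energy. Hence, uniformly in $i$ and with the appropriate sign,
\[
\frac1N\sum_{j\ne i}g(x_i-x_j)\le\frac1N\sum_{j\neq i}u_\pm(x_j)\le I_0+C\sqrt\e+o(1).
\]
If $|x_i|\le2\delta$, the left-hand side is at least $(1-\frac1N)(1+2\delta)^{-s}$. Fix $\e$, and then $\delta$ and $\theta_0$, so small that
\[
I_0+C\sqrt\e<(1+2\delta)^{-s}.
\]
For large $N$, no point of $\bx^N$ then lies in $\overline B_{2\delta}$. The constraints are inactive, and $\bx^N$ is a local minimizer of $E$ on $M^N$.

The sets $M_\pm\setminus B_{2\delta}$ are compact and disjoint, so every limit $\mu$ gives them masses $\theta$ and $1-\theta$. The equilibrium measure of $M$ is unique, hence symmetric. Thus $\mu\ne\sigma$ when $\theta\ne\frac12$. Passing to a subsequence along which $E(\bx^N)$ tends to its lower limit and $\mu_{\bx^N}$ converges, we conclude that $\liminf E(\bx^N)\ge I(\mu)>I(\sigma)$.
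\end{proof}

\end{document}
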